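# Scaling relations and superdiffusivity for two-dimensional oriented percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Kesten's scaling relations for oriented bond percolation on the square lattice. Near $p_c$, the percolation probability, the susceptibility, the edge speed and both correlation lengths are determined up to constant factors by critical quantities. In particular, the correlation lengths and the susceptibility diverge at the same rate on both sides of $p_c$. We also prove that the critical cluster is superdiffusive: its width at height $n$ is at least of order $n^{1/2+c}$. Finally, we determine the order of the height fluctuations in oriented Poisson percolation, confirming the scaling law conjectured by Cristali, Junge and Durrett.

## 1. Introduction

Let $\mathbb L=\{(x,t)\in\mathbb Z^2:x+t\text{ even}\}$. Under $P_p$, each oriented edge $(x,t)\to(x\pm1,t+1)$ is open independently with probability $p$. Write $A\to B$ if an open oriented path leads from $A$ to $B$. Let $\mathcal C$ be the cluster of the origin, $\ell_n=\mathbb Z\times\{n\}$, and
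$$\pi_p(n)=P_p(0\to\ell_n),\qquad \theta(p)=P_p(|\mathcal C|=\infty),\qquad \chi(p)=E_p[|\mathcal C|;|\mathcal C|<\infty].$$
Let $r_n$ be the rightmost position in $\ell_n$ reached from $(-\infty,0]\times\{0\}$. The edge speed is $\alpha(p)=\lim r_n/n=\inf_n E_pr_n/n$.

The correlation lengths are defined as in [DST, CJD]:

- $1/\xi_\parallel(p)$ is the exponential decay rate of $P_p(0\to\ell_n,\ |\mathcal C|<\infty)$.
- $1/\xi_\perp(p)$ is the decay rate of $P_p(\mathcal C\text{ meets }\{x\ge n\})$ if $p<p_c$, and of $P_p([-n,n]\times\{0\}\not\to\infty)$ if $p>p_c$.

Our bounds hold whether these rates are defined by upper or by lower limits.

Let $V_p(x,n)$ and $H_p(x,n)$ be the probabilities that an open path crosses $[0,x]\times[0,n]$ vertically, respectively from left to right. Put
$$\mathrm{hard}_p(x,n)=\min\{V_p(x,3n),H_p(3x,n)\},\qquad \mathrm{easy}_p(x,n)=\max\{V_p(3x,n),H_p(x,3n)\}.$$

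### Previous results

Kesten [K] proved the scaling relations for unoriented planar percolation. They underlie Nolin's analysis of gradient percolation [N2]. For the oriented model, Durrett and Tanaka [DT] and Sakai [S1] proved inequalities related to the predicted equalities.

Duminil-Copin, Tassion and Teixeira [DTT, Theorem 1.3] proved that there are integers $w_n$ and a constant $c>0$ such that, for large $n$,
$$\mathrm{hard}_{p_c}(w_n,n)\ge c,\qquad \mathrm{easy}_{p_c}(w_n,n)\le 1-c. \tag{1}$$
They showed that $w_n$ has the order of $E_{p_c}[r_n\mid0\to\ell_n]$ and that $cn^{2/5}\le w_n\le n^{1-c}$. These are still the bounds quoted in [LV]. They also proposed scaling relations as an application of (1).

Sakai [S2] used (1) to prove the hyperscaling equality at $p_c$, with a consequence for the subcritical susceptibility. To my knowledge, the relations involving $\theta$, and those comparing the two sides of $p_c$, have remained open.

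Cristali, Junge and Durrett [CJD] conjectured that the height of the oriented Poisson percolation cluster fluctuates on the scale $N^{\nu_\parallel/(1+\nu_\parallel)}\approx N^{0.634}$, where $\nu_\parallel$ is the exponent of $\xi_\parallel$. They identified the lack of a near-critical theory as the obstacle.

### New results

Set $w_m=1$ for small $m$, and let
$$w(n)=\max_{m\le n}w_m,\qquad R(x,t)=[-x,x]\times[-t,t],\qquad \Lambda_n=R(w(n),n).$$
Let $\Delta_p(n)$ be the expected number of edges of $\Lambda_n$ that are pivotal for the vertical crossing of $R(3w(n),3n)$. Write $\pi=\pi_{p_c}$ and $\Delta=\Delta_{p_c}$. A *dyadic* number is a power of two. The symbols $\lesssim$ and $\asymp$ denote bounds up to constants independent of $p$ and of the scales.

**Theorem 1 (scaling relations).** Let $p\ne p_c$ be close to $p_c$, and let $L_*$ be the least dyadic number with $|p-p_c|\Delta(L_*)\ge1$. Then:

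1. $\pi_p(n)\asymp\pi(n)$ and $\Delta_p(n)\asymp\Delta(n)$ for dyadic $n\le L_*$.
2. $\xi_\parallel(p)\asymp L_*$ and $\xi_\perp(p)\asymp w(L_*)$.
3. If $p>p_c$, then $\theta(p)\asymp\pi(L_*)$ and $\alpha(p)\asymp w(L_*)/L_*$.
4. $\chi(p)\asymp L_*\,w(L_*)\,\pi(L_*)^2$.

Thus each of $\xi_\parallel,\xi_\perp,\chi$ has the same order at $p_c+\varepsilon$ as at $p_c-\varepsilon$. Above $p_c$,
$$\theta\asymp\pi(\xi_\parallel),\qquad \alpha\asymp\xi_\perp/\xi_\parallel,\qquad \chi\asymp\xi_\parallel\,\xi_\perp\,\theta^2 .$$
If the usual critical exponents exist, with $\pi(n)=n^{-\delta+o(1)}$ and primes denoting the supercritical side, then
$$\nu_\parallel=\nu_\parallel',\quad \nu_\perp=\nu_\perp',\quad\gamma=\gamma',\quad \beta=\delta\nu_\parallel,\quad 2\beta+\gamma=\nu_\parallel+\nu_\perp,$$
and the edge speed has exponent $\nu_\parallel-\nu_\perp$.

**Theorem 2 (superdiffusivity).** There is $c>0$ such that $\mathrm{Var}_{p_c}(r_n)\ge cn^{1+c}$ and $w(n)\ge cn^{1/2+c}$ for all $n\ge1$.

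In Poisson percolation, an edge at height $y>0$ is open with probability $\rho(y)=1-\exp(-Ty^{-\beta_0})$, where $\beta_0>0$ is fixed and $T\to\infty$. Define $N$ by $\rho(N)=p_c$. By [CJD], the cluster of the origin has a limit shape, whose flat top is $[-\kappa N,\kappa N]\times\{N\}$ for some $\kappa>0$. Let $d(N)$ be the least dyadic $d$ with $d\,\Delta(d)\ge N$.

**Theorem 3 (the Poisson front).**

(a) Fix $\kappa_0<\kappa$, and let $|x|\le\kappa_0N$ and $d=d(N)$. Let $Y(x)$ be the largest height reached by the cluster in the column $[x-w(d),x+w(d)]$. Then $(Y(x)-N)/d$ is tight as $T\to\infty$, and every subsequential limit has support unbounded in both directions.

(b) Let $Y$ be the total height of the cluster. With probability tending to one, $Y-N\asymp d(N/\log N)\log N$.

If $\nu_\parallel$ exists, Theorem 1 shows that both scales are $N^{\nu_\parallel/(1+\nu_\parallel)+o(1)}$, which is the conjectured law. The figure $0.634$ comes from the numerical value of $\nu_\parallel$. We do not prove that the exponents exist, and none of the three theorems assumes it.

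The main step is quasi-multiplicativity of pivotal probabilities (Section 3). We obtain it without constructing or separating dual arms: we first glue the open arms, then condition on them and remove all bypasses by Harris' inequality. The induction over scales and the use of differential inequalities follow Kesten's strategy [K, N1].

**Conventions.** The parameter $p$ is close to $p_c$. We ignore rounding and the parity of corners of rectangles. An edge belongs to a rectangle if both its ends do, and a path *avoids* a rectangle if it uses none of its edges. We view a path as a function of time. Its *duration* is its number of steps and its *extent* is its horizontal diameter. Two paths that change order share a vertex. We use Harris' inequality and the reflection and time-reversal symmetries freely.

## 2. Crossing estimates

### Three constructions

*Switching.* Call a rectangle a *switch* if it is crossed from left to right and from right to left. Let $\gamma,\gamma'$ be open vertical crossings of a switch. Then an open path lying between them joins the start of $\gamma$ to the end of $\gamma'$. This is clear if they meet. If, say, $\gamma<\gamma'$, use the left-right crossing from its last visit to $\gamma$ before its first visit to $\gamma'$.

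*Chaining.* Given $x$ and $n$, call $(i,j)\in\mathbb L$ *good* if:

- $[2ix,(2i+1)x]\times[jn,(j+2)n]$ is crossed vertically;
- $[2ix,(2i+3)x]\times[(j+1)n,(j+2)n]$ is crossed from left to right;
- $[(2i-2)x,(2i+1)x]\times[(j+1)n,(j+2)n]$ is crossed from right to left.

These events are increasing, have a bounded range of dependence, and have probability at least $\mathrm{hard}_p(x,n)^3$. An oriented path of good sites yields an open path through the corresponding rectangles.

*Blocking.* Consider an open path of duration at least $2n$ or extent at least $2x$. Near its starting point it crosses a rectangle of the grid $x\mathbb Z\times n\mathbb Z$: either a $3x\times n$ rectangle vertically, or an $x\times3n$ rectangle horizontally. Each such crossing has probability at most $\mathrm{easy}_p(x,n)$.

### The critical width

The next lemma is essentially contained in [DTT]. We need it in ratio form.

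**Lemma 4.** We have $w_n\asymp w(n)\le n$ and $E_{p_c}r_n^2\lesssim w(n)^2$. There is $a>0$ such that, for $m\le n$,
$$(n/m)^a\lesssim w(n)/w(m)\lesssim(n/m)^{1-a}.$$

*Proof.* Work at $p_c$ and at large scales. Since $H(3w_n,n)>0$, we have $w_n\le n$. For $m\le n$, cutting into disjoint rectangles gives
$$c\le H(3w_m,m)\le(1-c)^{\lfloor3w_m/w_n\rfloor},$$
so $w(n)\asymp w_n$. Likewise $H(3w_n,Jn)\ge1-(1-c)^J$. By (1), this forces $w_{Jn}>3w_n$ for a large fixed $J$, which gives the lower bound on the ratio. The same cutting gives $P(|r_n|>kw_n)\le2(1-c)^k$, and hence the moment bound.

Write $w=w_n$, and let all rectangles have time interval $[0,n]$. Vertical crossings of $[-w,0]$ and $[w,2w]$, together with a left-right crossing of $[-w,2w]$, force $r_n\ge w$. If $[-2w,w]$ has no vertical crossing, and neither $[-2w,-w]$ nor $[0,w]$ has a left-right crossing, then $r_n\le-w$. Both events have probability at least $c^3$. In particular $Er_n^+\asymp w$.

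Now $r_{2n}\le r_n+r_n'$, where $r_n'$ is an independent copy of $r_n$. Therefore
$$Er_{2n}^+\le2Er_n^+-c^6w\le(2-c')Er_n^+ .$$
Iterating gives the upper bound. ∎

### The finite-size length

Fix a small constant $\eta>0$ and a large constant $n_*$. Let $L=L(p)$ be the least dyadic $n\ge n_*$ such that, for some $x\geq1$,
$$\mathrm{hard}_p(x,n)>1-\eta\quad\text{or}\quad\mathrm{easy}_p(x,n)<\eta. \tag{2}$$
Comparing $x$ with $w_n$ in (1) shows that the first alternative requires $p>p_c$ and the second requires $p<p_c$. It also shows, by continuity, that $L(p)\to\infty=L(p_c)$ as $p\to p_c$. We shall prove that $L\asymp L_*$.

Call a product measure *admissible* if all its edge parameters lie between $p_c$ and $p$.

**Lemma 5.** For every $K$ there are $c_K,n_K>0$ with the following property. Let $P$ be admissible and $n_K\le n\le KL$. Let $S$ be a rectangle with width in $[w(n)/K,Kw(n)]$ and height in $[n/K,Kn]$. Then each of these events has probability at least $c_K$:

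- $S$ is crossed vertically;
- $S$ is a switch;
- no open path in $S$ has duration at least $n/K$ or extent at least $w(n)/K$.

*Proof.* We use two results that hold uniformly in $p$ [DTT, Theorem 2.1 and Lemma 2.4]. First, there are $b\in(0,1)$ and an increasing homeomorphism $\phi$ of $[0,1]$ such that
$$\mathrm{hard}_p(x,m)\ge\phi(\min\{v(x),h(x)\}),\qquad v(x)=V_p(x,0.8bm),\quad h(x)=H_p(0.8x,bm).$$
Second, for every $D>1.1$ there is $C$ such that
$$\max\{V_p(Dx,m),H_p(x,Dm)\}\le1-\big(1-\max\{V_p(1.1x,m),H_p(x,1.1m)\}\big)^C.$$

Let $n_*\le m<L$ be dyadic. As in [DTT], choose $y$ with $v(y)<h(y)$ and $v(y+1)\ge h(y+1)$. It is large because $n_*$ is large. For a suitable $x\in\{y,y+1\}$,
$$u:=\max\{v(y),h(y+1)\}=\min\{v(x),h(x)\}.$$
The first result gives $\mathrm{hard}_p(x,m)\ge\phi(u)$. The second, applied to the dimensions $0.8(y+1)$ and $0.8bm$, gives $\mathrm{easy}_p(x,m)\le1-(1-u)^C$. Since (2) fails, $u$ is bounded away from $0$ and $1$. Hence
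$$\mathrm{hard}_p(x,m)\ge c,\qquad\mathrm{easy}_p(x,m)\le1-c.$$

One of these two inequalities also holds at $p_c$, by monotonicity. But $\mathrm{hard}_{p_c}(x,m)\to0$ and $\mathrm{easy}_{p_c}(x,m)\to1$ as $x/w(m)$ tends to $0$ or $\infty$. For large ratios, cut into columns of width $w_m$ and use (1). For small ratios, cut into rows of height $3m'\ll m$ with $w_{m'}\ge x$, which Lemma 4 permits. Therefore $x\asymp w(m)$.

Now take $m\asymp n/J$, with $J$ large depending on $K$. Measured in $x\times m$ cells, $S$ has width between $cJ^a/K$ and $CKJ^{1-a}$, and height between $cJ/K$ and $CKJ$. Chaining, blocking and Harris' inequality give the three bounds for $P_p$. They hold in the same way for $P_{p_c}$, and so for every admissible $P$. ∎

We record three consequences. They hold for admissible $P$ and large $m\le n\le KL$, with constants depending on $K$. We decrease $a$ if necessary.
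$$P(\text{a given }x\times Kn\text{ rectangle is crossed horizontally})\le Ce^{-cx/w(n)},\tag{3}$$
$$P(\Lambda_m\to\partial\Lambda_n\text{ or }\partial\Lambda_n\to\Lambda_m)\le C(m/n)^a,\tag{4}$$
$$V_p(w(n),kn)\ge e^{-Ck},\qquad H_p(kw(n),kn)\ge e^{-Ck}\qquad(k\ge1).\tag{5}$$
These follow from independence in disjoint columns, independence in disjoint annuli, and chaining, respectively.

**Lemma 6.** Suppose $L<\infty$.

(a) If $p<p_c$, then $P_p(\Lambda_L\to\partial R(kw(L),kL))\le Ce^{-ck}$.

(b) If $p>p_c$, then
$$P_p([-j,j]\times\{0\}\not\to\infty)\le Ce^{-cj/w(L)},$$
$$P_p(r_k\le ck\,w(L)/L\text{ for some }k\ge n)\le Ce^{-cn/L}.$$

(c) Let $p>p_c$ and $n\ge L$, and let $S$ have dimensions as in Lemma 5. With probability at least $1-C_K\exp(-c_K(n/L)^a)$, the rectangle $S$ is a switch and is crossed vertically.

*Proof.* The number $x$ in (2) satisfies $x\asymp w(L)$. This follows from the cutting argument above, with Lemma 5 in place of (1).

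For (a), call an $x\times L$ cell bad if an open path of duration $2L$ or extent $2x$ starts in it. By blocking, a cell is bad with probability at most $C\eta$, and the dependence has bounded range. The event in (a) produces a chain of at least $ck-C$ adjacent bad cells starting near the origin. Peierls' argument applies when $\eta$ is small.

For $p>p_c$, the good sites dominate independent site percolation of density close to one [LSS]. In that model, the contour argument [D, §§10–11] gives three bounds:

- an interval of $k$ sites fails to percolate with probability at most $Ce^{-ck}$;
- the right edge at time $k$ is below $k/2$ with probability at most $Ce^{-ck}$;
- a corridor of width $k$ and height $k'$ has no vertical crossing with probability at most $Ck'e^{-ck}$.

The first two give (b). The third gives the vertical crossing in (c), because $w(n)/w(L)\gtrsim(n/L)^a$. The horizontal crossings follow from (b), because $n\,w(L)/L\gtrsim(n/L)^aw(n)$. ∎

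## 3. Quasi-multiplicativity

In Sections 3 and 4, $P$ is admissible and all scales are at most an arbitrary fixed multiple of $L$. Constants may depend on that multiple. We identify a configuration $\omega$ with its set of open edges.

**Lemma 7.** Let $\mathcal G$ be a finite family of edge sets, and let $D,F$ be decreasing events. Then
$$P(D,\ \exists\gamma\in\mathcal G:\gamma\subset\omega\text{ and }\omega\setminus\gamma\in F)\ \ge\ P(F)\,P(D,\ \exists\gamma\in\mathcal G:\gamma\subset\omega).$$

*Proof.* Order $\mathcal G$, and condition on a given $\gamma$ being open. The event that $D$ occurs and no earlier member of $\mathcal G$ is open is decreasing in the remaining edges. So is $\{\omega\setminus\gamma\in F\}$, which has probability at least $P(F)$. Apply Harris' inequality and sum over $\gamma$. ∎

Let $R=R(x,t)\subset R'=R(x',t')$. An *arm pair* for $(R,R')$ consists of a path $\gamma^-$ on $[-2t',-t/2]$ and a path $\gamma^+$ on $[t/2,2t']$ such that
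$$|\gamma^\pm(s)|\le x'/2\ \text{ for all }s,\qquad|\gamma^\pm(s)|<x\ \text{ for }|s|\le t.$$
Let $D(R,R')$ be the event that no open vertical crossing of $R'$ avoids $R$. Let $G(R,R')$ be the event that $D(R,R')$ occurs and some arm pair is open, and put $g(R,R')=P(G(R,R'))$. The arms overshoot the annulus at both ends, and $G$ is increasing in the overshoot regions.

The event $D(R,R)$ always occurs. So $g(R,R)\ge c_K$ for rectangles as in Lemma 5.

**Lemma 8 (gluing).** Let $R_i=R(x_i,t_i)$ satisfy $R_1\subset R_2\subset R_3\subset R_4$ and $t_3=2t_2$. Suppose that $x_2,x_3\in[w(t_2)/K,Kw(t_2)]$ and that $t_2$ is large in terms of $K$. Then
$$g(R_1,R_4)\ge c_K\,g(R_1,R_2)\,g(R_3,R_4).$$

*Proof. Step 1: joining the arms.* Let $Z$ be the set of edges in the two rectangles $[-x_3,x_3]\times\pm[t_2,t_3]$. Let $X$ be the event that both rectangles are switches.

The event $G(R_1,R_2)$ depends only on $R_2\cup Z$, and $G(R_3,R_4)$ does not depend on $R_2$. Both are increasing in $Z$. Condition on the edges outside $Z$ and apply Harris' inequality. The conditional probabilities of the two events are independent random variables, so
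$$P\big(G(R_1,R_2)\cap G(R_3,R_4)\cap X\big)\ge c_K\,g(R_1,R_2)\,g(R_3,R_4).$$
On this event, switching produces an open arm pair $\gamma=(\gamma^-,\gamma^+)$ for $(R_1,R_4)$ such that
$$|\gamma^\pm(s)|\le x_2/2\ \text{ for }|s|\le t_2,\qquad|\gamma^\pm(s)|<x_3\ \text{ for }|s|\le t_3.\tag{6}$$

*Step 2: removing bypasses.* Let $F$ be the event that no open path in $R(2x_3,2t_3)$ has duration at least $t_2$ or extent at least $x_2/2$. By Lemma 5, $P(F)\ge c_K$. Apply Lemma 7 to the arm pairs satisfying (6), with $D=D(R_1,R_2)\cap D(R_3,R_4)$. It remains to show that $D(R_1,R_4)$ occurs whenever $D$ occurs, $\gamma$ is open, and $\omega\setminus\gamma\in F$.

Suppose that an open vertical crossing $\tau$ of $R_4$ avoids $R_1$. Let $s^-$ be the last time it meets $\gamma^-$, or $-t_4$ if there is none. Let $s^+$ be the first time it meets $\gamma^+$, or $t_4$ if there is none. The arms lie in the interior of $R_1$ at times $|s|<t_1$, so $s^-\le-t_1$ and $s^+\ge t_1$.

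The segment $\sigma=\tau|_{[s^-,s^+]}$ is open in $\omega\setminus\gamma$. Following $\gamma^-$, then $\sigma$, then $\gamma^+$ gives an open vertical crossing $\tau'$ of $R_4$ that avoids $R_1$.

If $\sigma$ avoids $R_3$, then $|s^\pm|\ge t_3$ by (6). Thus $\tau'$ avoids $R_3$, contradicting $D(R_3,R_4)$.

Otherwise $\sigma$ meets $R_3$. By $F$ it cannot leave $R(2x_3,2t_3)$, and it has duration less than $t_2$ and extent less than $x_2/2$. So both its ends lie on the arms, at times in $(-t_2,t_2)$, and (6) gives $|\sigma|\le x_2$. The restriction of $\tau'$ to $[-t_2,t_2]$ now contradicts $D(R_1,R_2)$. ∎

Write $g(m,n)=g(\Lambda_m,\Lambda_n)$. For large dyadic $l\le m<n$, Lemma 8 gives
$$g(l,m)\,g(2m,n)\lesssim g(l,n),\qquad g(2m,n)+g(m,n/2)\lesssim g(m,n).\tag{7}$$

A set of edges is *pivotal* for an increasing event if the event occurs when the set is opened and fails when it is closed. For $m<n$, let $\mathcal A(m,n)$ be the event that $\Lambda_m$ is pivotal for $\{u\to v\text{ in }\Lambda_n\}$ for some $u,v\in\partial\Lambda_n$. It depends only on the edges of $\Lambda_n$ outside $\Lambda_m$. Let $\mathcal A(n,n)$ be the sure event, and put $q(m,n)=P(\mathcal A(m,n))$. A superscript $z$ denotes translation by $z$.

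When $\Lambda_m$ is pivotal for a connection, there is a connecting path that is open outside $\Lambda_m$. By rerouting inside $\Lambda_m$, we may assume that it meets $\Lambda_m$ in a single segment. We call such a path a *witness*. Restricting a witness to its passage through $\Lambda_n$ proves the following.

**(Localization)** Suppose that $\Lambda_n\subset S$, and that $A$ and $B$ miss the interior of $\Lambda_n$. If some set of edges of $\Lambda_m$ is pivotal for $\{A\to B\text{ in }S\}$, then $\mathcal A(m,n)$ occurs.

In particular, $\mathcal A(m,n)$ increases with $m$ and decreases with $n$, and $q(l,n)\le q(l,m)q(m,n)$. Since $w(m)\le m$, the two arms of an arm pair can be joined inside $\Lambda_m$. Hence
$$g(m,n)\le P(\Lambda_m\text{ is pivotal for the vertical crossing of }\Lambda_n)\le q(m,n).\tag{8}$$

**Proposition 9.** There is a dyadic constant $m_0$ such that, for dyadic $m_0\le l\le m\le n$,
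$$q(m,n)\asymp g(m,n),\qquad q(l,n)\asymp q(l,m)\,q(m,n),\qquad q(n,2n)\asymp1.$$

*Proof.* By (7) and (8), it suffices to prove $q\lesssim g$. Let $J$ be a large dyadic number. We claim that, for $n\ge J^2m$ and $m$ large in terms of $J$,
$$q(m,n)\le C_J\,g(m,n)+Ce^{-cJ^a}\big[q(Jm,n)+q(m,n/J)\big],\tag{9}$$
where $c$ and $C$ do not depend on $J$.

This claim implies the proposition. By (7), $g(Jm,n)+g(m,n/J)\le J^{C}g(m,n)$. Fix $J$ so that $Ce^{-cJ^a}J^C\le1/2$, and then fix $m_0$. When $n<J^2m$, we have $q\le1\lesssim g$. Induction on $n/m$ using (9) then bounds $q/g$ uniformly.

*Step 1: fast witnesses are rare.* Put $n'=n/J$. Consider the event that one of the rectangles $\pm[w(m),w(Jm)]\times[-2m,2m]$ is crossed horizontally. It is independent of $\mathcal A(Jm,n)$. Consider also the event that one of $\pm[w(n'),w(n)/2]\times[-3n',3n']$ is crossed horizontally. It is independent of $\mathcal A(m,n')$. By (3) and Lemma 4, each has probability at most $Ce^{-cJ^a}$. These events account for the last term of (9).

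Suppose that $\mathcal A(m,n)$ occurs and neither of them does. Then a witness $\gamma$ is defined throughout $[-3n',3n']$ and satisfies $|\gamma|<w(n)/2$ there. It contains an open arm pair for
$$R=R(w(Jm),2m),\qquad R'=R(w(n),n').$$

*Step 2: there are few possible boundary conditions.* Consider the slab $[-w(n),w(n)]\times[-3n',-2n']$. For $u$ on its bottom, let $A(u)$ be the set of vertices on its top reached from $u$ within the slab. Let $\mathcal N$ be the maximal number of disjoint open vertical crossings of the slab.

Open paths from $u$ to $\max A(u)$ and from $u'$ to $\max A(u')$ are disjoint whenever these maxima differ. So $\max A(u)$ takes at most $\mathcal N$ values, and so does $\min A(u)$. By path crossing, $A(u)$ consists of all points of $\bigcup_{u'}A(u')$ between its two extremes. There are therefore at most $\mathcal N^2$ distinct nonempty sets $A(u)$. Lemma 5 and the BK inequality give $E\mathcal N^2\le C_J$.

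The same holds for the sets $B(v)\subset\ell_{2n'}$ defined by time reversal in the slab between heights $2n'$ and $3n'$.

For fixed $A\subset\ell_{-2n'}$ and $B\subset\ell_{2n'}$, let $\mathcal E_{A,B}$ be the event that:

- some open arm pair for $(R,R')$ starts in $A$ and ends in $B$;
- no open path from $A$ to $B$ in $R(w(n),2n')$ avoids $\Lambda_m$.

This event is independent of the two slabs. In the situation at the end of Step 1, it occurs for the sets $A(u)$ and $B(v)$, where $u$ and $v$ are the vertices of $\gamma$ at heights $-3n'$ and $3n'$. Conditioning on the slabs, that situation has probability at most $C_J\max_{A,B}P(\mathcal E_{A,B})$.

*Step 3: comparison with $g$.* Apply Lemma 7 to $\mathcal E_{A,B}$, with $F$ the event that no open path in $R'$ has duration $n'/2$. On the resulting event, every open vertical crossing of $R'$ meets $\gamma^-$ by time $-n'/2$, and meets $\gamma^+$ at or after time $n'/2$. If it avoided $R$, we would obtain an open path from $A$ to $B$ avoiding $\Lambda_m$. Thus $D(R,R')$ holds, and
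$$P(\mathcal E_{A,B})\le C_J\,g(R,R').$$

Finally, apply Lemma 8 with $R_1=R_2=\Lambda_m$ to replace $R$ by $\Lambda_m$. Apply it $\log_2J$ more times, with $R_3=R_4$, to double the height of $R'$ until it becomes $\Lambda_n$. This gives $g(R,R')\le C_J\,g(m,n)$ and proves (9). ∎

Write $q(n)=q(m_0,n)$. A subscript indicates the measure or its parameter.

**Corollary 10.** Let $m_0\le m\le n$ be dyadic.

(a) For $s$ between $p_c$ and $p$, we have $\Delta_s(n)\asymp n\,w(n)\,q_s(n)$. In particular $\Delta_s(2n)\asymp\Delta_s(n)$.

(b) Let $I=[-w(n),w(n)]$, $B\subset\ell_{2n}$ and $U_B=\{I\times\{-2n\}\to B\}$. If $z=(x,t)$ and $|t|\le n$, then
$$P(z+\Lambda_m\text{ is pivotal for }U_B)\lesssim q^z(m,n)\,e^{-c|x|/w(n)}.$$

*Proof.* The upper bound in (a) follows from localization. For the lower bound, take $z$ with $z+\Lambda_{m_0}\subset\Lambda_n$. The translate by $z$ of $G(\Lambda_{m_0},R(4w(n),2n))$ has probability $\gtrsim q_s(n)$, by Lemma 8. It makes $z+\Lambda_{m_0}$ pivotal for the vertical crossing of $R(3w(n),3n)$. Given that this bounded box is pivotal, one of its edges is pivotal with probability at least $c$. Sum over $z$.

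In (b), pivotality implies $\mathcal A^z(m,n)$. If $|x|>3w(n)$, it also requires a horizontal crossing of the vertical band between $I$ and $z+\Lambda_n$ during $[-2n,2n]$. These two events are independent, and (3) applies. ∎

## 4. Stability below the correlation length

**Lemma 11.** For $s$ between $p_c$ and $p$ and dyadic $m_0\le m\le n$,
$$\Delta_s(n)\gtrsim(n/m)^a\,\Delta_s(m).$$

*Proof.* We use the inequality of [OSSS]. Let $f$ be a Boolean function of independent variables $X_i$, and let $X'$ be an independent copy of $X$. If a randomized algorithm determines $f$ and reads $X_i$ with probability $\delta_i$, then
$$P(f(X)\ne f(X'))\le\sum_i\delta_i\,P(\text{resampling }X_i\text{ changes }f).$$

Assume $m\le n/2$, and let $U=U_{\ell_{2n}}$. Tile the strip $\Sigma=\mathbb Z\times[-n,n]$ by translates of $\Lambda_m$. We apply the inequality to the tiles, conditionally on the edges outside $\Sigma$. Only finitely many tiles matter.

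The algorithm chooses $t\in[-n,n]$ uniformly and explores the forward and backward clusters of $\ell_t$ in $\Sigma$, tile by tile. This determines $U$. By (4), averaged over $t$, each tile is read with probability at most $C(m/n)^a$, whatever the outside configuration.

Let $\omega'$ be $\omega$ with $\Sigma$ resampled. Corollary 10 and Proposition 9 give
$$P_s(\omega\in U,\ \omega'\notin U)\lesssim\Big(\frac mn\Big)^a\frac{n\,w(n)}{m\,w(m)}\,q_s(m,n)\asymp\Big(\frac mn\Big)^a\frac{\Delta_s(n)}{\Delta_s(m)}.$$

It remains to bound the left side from below. Require that $\omega$ crosses $I\times[-2n,2n]$ vertically. Require that $\omega'$ has no vertical crossing of $R(2w(n),n)$ and no horizontal crossing of $\pm[w(n),2w(n)]\times[-2n,2n]$. The two requirements are independent, and each has probability at least $c$. ∎

Put $\varepsilon=|p-p_c|$. Fix a dyadic $\lambda\ge8$ such that $w(\lambda k/2)\ge4w(k)$ for all $k$. Let $f$ be an edge of $\Lambda_k$ not in $\Lambda_{k/2}$, with initial vertex $z$. Then $\Lambda_{k/\lambda}$ and $z+\Lambda_{k/\lambda}$ are disjoint subsets of $\Lambda_{\lambda k}$.

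**Proposition 12.** If $p\ne p_c$, then $L<\infty$. For every fixed $K$, every admissible $P$ and all dyadic $m_0\le n\le KL$,
$$q_P(n)\asymp q_{p_c}(n),\qquad\varepsilon\Delta(n)\lesssim1.$$

*Proof.* Let $M(n)$ be the supremum of $|\log(q_P(m)/q_{p_c}(m))|$ over admissible $P$ and dyadic $m\in[m_0,n]$. Then $M(m_0)=0$, and $M(2n)\le M(n)+C_1$ by Proposition 9. We claim that
$$M(n)\le C_2+C_2\,e^{M(n)}\,\varepsilon\Delta(n).\tag{10}$$

Given $P$, let $Q_u$, $0\le u\le1$, interpolate the edge parameters linearly from $p_c$ to those of $P$ inside $\Lambda_n$. Outside $\Lambda_n$, keep the parameter $p_c$. Let $E$ be the event that $\Lambda_{m_0}$ is pivotal for the vertical crossing of $\Lambda_{\lambda n}$. By (8) and Proposition 9, $Q_u(E)\asymp q_{Q_u}(n)$. Moreover,
$$\Big|\frac{d}{du}Q_u(E)\Big|\le\varepsilon\sum_{f\in\Lambda_n}Q_u(\text{changing }f\text{ changes }1_E).$$

Let $f$ lie in $\Lambda_k$ but not in $\Lambda_{k/2}$, where $\lambda m_0\le k\le n$, and let $z$ be its initial vertex. Suppose that changing $f$ changes $1_E$. Then $E$ holds for one state of $f$, so $\mathcal A(m_0,k/\lambda)$ and $\mathcal A(\lambda k,\lambda n)$ occur. Also, $f$ is pivotal for the crossing either when $\Lambda_{m_0}$ is fully open or when it is fully closed. So $\mathcal A^z(m_0,k/\lambda)$ occurs.

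These three events are independent, and translates of admissible measures are admissible. By Proposition 9, the term of $f$ is at most
$$C\,Q_u(E)\,e^{M(n)}\,q_{p_c}(k).$$
Each of the boundedly many remaining edges contributes at most $CQ_u(E)$. Summing over dyadic $k$, with Corollary 10 and Lemma 11,
$$\Big|\frac d{du}\log Q_u(E)\Big|\lesssim\varepsilon e^{M(n)}\sum_{k\le n}\Delta(k)\lesssim\varepsilon e^{M(n)}\Delta(n).$$
Integrating, at scale $n$ and at each smaller scale, proves (10).

Let $\delta_0=(C_2e^{C_1+C_2+1})^{-1}$. Let $n_1$ be the first dyadic $n\ge m_0$ with $\varepsilon\Delta(n)>\delta_0$. It is finite by Lemma 11 at $p_c$, and $\varepsilon\Delta(n_1)\asymp1$. Induction using (10) gives $M(n)\le C_2+1$ whenever $n<n_1$ and $n\le KL$.

If $n_1\le n\le KL$, then $M(n_1)\le C$. Russo's formula and Lemma 11 give
$$1\ge\Big|\int_{p_c}^p\Delta_s(n)\,ds\Big|\gtrsim(n/n_1)^a\,\varepsilon\Delta(n_1)\gtrsim(n/n_1)^a.$$
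Hence $KL\lesssim n_1$. Only boundedly many doublings remain beyond $n_1$, and the proposition follows. ∎

**Proposition 13.** We have $\varepsilon\Delta(L)\asymp1$. Consequently $L\asymp L_*$.

*Proof.* Only the lower bound remains. Let $n=KL$, with a dyadic constant $K$ chosen below. Let $P'$ have parameter $p$ in $\Sigma=\mathbb Z\times[-n,n]$ and $p_c$ elsewhere. Russo's formula, Corollary 10(b) and Proposition 12 give, for every $B\subset\ell_{2n}$,
$$|P'(U_B)-P_{p_c}(U_B)|\le C_K\,\varepsilon\Delta(L).$$
We choose $K$ and $B$ so that the left side is at least a positive constant. Write $w=w(n)$. Below, $c$ and $C$ do not depend on $j$ or $K$.

If $p<p_c$, take $B=\ell_{2n}$, so that $P_{p_c}(U_B)\ge c$. By (3) at $p_c$ and Lemma 6(a),
$$P'(U_B)\le Ce^{-cj}+V_p(2jw,2n)\le Ce^{-cj}+CjKe^{-cK}.$$
Take $j$ large, and then $K$ large.

If $p>p_c$, take $B=[jw,\infty)\times\{2n\}$, so that $P_{p_c}(U_B)\le Ce^{-cj}$. The event $U_B$ occurs if $I\times[-2n,n]$ and $[jw,(j+1)w]\times[-n,2n]$ are crossed vertically and $[-w,(j+1)w]\times[-n,n]$ is crossed from left to right. Thus $P'(U_B)\ge c\,H_p((j+2)w,2n)$. Take $j$ large, and then use Lemma 6(c) to choose $K$ so that the last factor exceeds $1/2$.

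Finally, $L\asymp L_*$ follows from Lemma 11 at $p_c$. ∎

We turn to the survival probability. Part (a) of the next lemma appears at $p_c$ in [DTT, S2].

**Lemma 14.** For large $m$ and for $4m\le n\le\infty$, with no restriction on $n/L$:

(a) $P(0\to\ell_m\text{ in }\Lambda_m)\gtrsim P(0\to\partial\Lambda_m)$.

(b) $P(0\to\ell_n)\gtrsim P(0\to\partial\Lambda_m)\,P((0,2m)+\Lambda_m\to\ell_n)$.

*Proof.* Let $w=w(m)$. For (a), add vertical crossings of $[-w,0]\times[0,m]$ and $[0,w]\times[0,m]$. A path from $0$ to a lateral side of $\Lambda_m$ meets one of them.

For (b), add vertical crossings of $\pm[w,2w]\times[0,4m]$, which we call fences. Require also that $[-2w,2w]\times[0,m]$ and $[-2w,2w]\times[3m,4m]$ are switches. On the event in (a), the origin is then joined to both fences from time $m$ onwards. A path from $(0,2m)+\Lambda_m$ to $\ell_n$ either meets a fence or crosses the upper switch vertically. In both cases $0\to\ell_n$. Apply Harris' inequality. ∎

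In particular, $P(0\to\partial\Lambda_m)\asymp P(0\to\ell_m)\asymp P(0\to\ell_{4m})$. For a homogeneous admissible parameter $s$, translation gives
$$\pi_s(m)\,P_s(\Lambda_m\to\ell_n)\lesssim\pi_s(n)\qquad(1\le n\le\infty).\tag{11}$$

**Proposition 15.** For every fixed $K$ and all $n\le KL$, we have $\pi_p(n)\asymp\pi(n)$.

*Proof.* We may take $n$ large and dyadic. Let $Q_s$ have parameter $s$ below height $n$ and $p_c$ above. For $E=\{0\to\ell_{4n}\}$ we have $Q_s(E)\asymp\pi_s(n)$. Let $f$ be an edge starting at $z=(x,t)$, with $0\le t<n$.

Suppose first that $f$ lies in $\Lambda_k$ but not in $\Lambda_{k/2}$, where $\lambda m_0\le k\le n$. Its pivotality for $E$ implies the independent events
$$\{0\to\partial\Lambda_{k/\lambda}\},\qquad\mathcal A^z(m_0,k/\lambda),\qquad\{\Lambda_{\lambda k}\to\ell_n\}.$$
By (11) and Proposition 12, this has probability $\lesssim\pi_s(n)\,q_{p_c}(k)$.

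If $f\notin\Lambda_n$, pivotality implies the first two events with $k=n$, and a horizontal crossing of the band between their boxes. This has probability $\lesssim\pi_s(n)\,q_{p_c}(n)\,e^{-c|x|/w(n)}$.

The boundedly many remaining edges contribute $O(\pi_s(n))$. Summing gives $\frac d{ds}\log Q_s(E)\lesssim\Delta(n)$. Integrate and use $\varepsilon\Delta(n)\lesssim1$. ∎

## 5. Proof of Theorem 1

Part 1 follows from Corollary 10 and Propositions 12, 13 and 15. In the other parts we may replace $L_*$ by $L$.

**Percolation probability and speed.** Let $p>p_c$. Clearly $\theta(p)\le\pi_p(L)\asymp\pi(L)$. By Lemma 6(b), $P_p(\Lambda_{KL}\to\infty)\ge1/2$ for a large constant $K$. So (11) gives $\theta(p)\gtrsim\pi(L)$.

Lemma 6(b) also gives $\alpha(p)\gtrsim w(L)/L$. Conversely, $\alpha(p)\le E_pr_L/L\lesssim w(L)/L$ by (3).

**Correlation lengths.** For $p<p_c$, the upper bounds follow from Lemma 6(a). The lower bounds follow from (5) and a union bound over the starting point of the crossing.

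Let $p>p_c$, and let $l_k$ be the leftmost position in $\ell_k$ reached from $[0,\infty)\times\{0\}$. The cluster $\mathcal C$ dies at the first time $k$ with $r_k<l_k$ [D, §3]. Hence
$$\{0\to\ell_n,\ |\mathcal C|<\infty\}\subset E_n:=\{r_k<0\text{ or }l_k>0\text{ for some }k\ge n\}.\tag{12}$$
Lemma 6(b) gives $P_p(E_n)\le Ce^{-cn/L}$, so $\xi_\parallel\lesssim L$. It also gives $\xi_\perp\lesssim w(L)$.

Conversely, by (5), the origin reaches $\ell_{kL}$ inside $R(w(L),kL)$ with probability at least $e^{-Ck}/(w(L)+1)$. Independently, no open path joins this rectangle to $\partial R(2w(L),(k+1)L)$ with probability at least $e^{-Ck}$. For this, apply the last bound of Lemma 5 in $O(k)$ overlapping boxes. Thus $\xi_\parallel\gtrsim L$. The same blocking around $R(kw(L),L)$ gives $\xi_\perp\gtrsim w(L)$.

**Susceptibility, lower bound.** We adapt the critical argument of [S2]. Let $L/2\le n\le L$ and $|x|\le w(n)$. Use Lemma 14(a) forwards from $0$ and backwards from $(x,n)$, and make $[-2w(n),2w(n)]\times[0,n]$ a switch. This gives
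$$P_p\big(0\to(x,n)\text{ in }R(2w(L),L)\big)\gtrsim\pi(L)^2.$$
Independently, with probability at least $c$, the edges outside this rectangle do not join it to infinity. Summing over $(x,n)$ gives the lower bound.

**Susceptibility, upper bound.** Let $n$ be large and $m=\min(n/4,L)$. Splitting a path near its two ends gives
$$\sum_xP_p(0\to(x,n))\lesssim\pi(m)^2\sum_xP_p\big(\Lambda_m\to(x,n)+\Lambda_m\big).$$
By (3) and the Markov property, each time slab of height $m$ adds $O(w(m))$ to the expected horizontal range reached from $\Lambda_m$. So the last sum is $O(w(m)\,n/m)$.

If $p<p_c$ and $n\ge4L$, Lemma 6(a) bounds that sum by $Cw(L)e^{-cn/L}$. If $p>p_c$, the event $E_n$ in (12) is decreasing, so Harris' inequality gives
$$P_p(0\to(x,n),\ |\mathcal C|<\infty)\le Ce^{-cn/L}\,P_p(0\to(x,n)).$$
In both cases,
$$\chi(p)\lesssim\sum_{1\le m\le L}w(m)\pi(m)^2+L\,w(L)\pi(L)^2.$$

Finally, a vertical crossing of $\Lambda_L$ meets $\ell_0$ in one of $O(w(L)/w(m))$ intervals of length $w(m)$. Its two halves use disjoint edges, so (11) at $p_c$ gives
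$$1\lesssim\frac{w(L)}{w(m)}\Big(\frac{\pi(L)}{\pi(m)}\Big)^2.$$
Every term of the sum is therefore $O(w(L)\pi(L)^2)$. ∎

## 6. Proof of Theorem 2

This section uses only Section 2, with $p=p_c$. Durrett [D, §3] observed that adding a particle to the right of a configuration raises the expected right edge by at least $2$. We show that the gaps in a typical configuration improve this constant to a power of $n$.

**Step 1: reduction to a response function.** Let $\zeta_t$ be the set of positions in $\ell_t$ reached from $(-\infty,0]\times\{0\}$. Let $e_t$ be the edge from $(r_{t-1},t-1)$ to $(r_{t-1}+1,t)$. Let $\psi_t$ be the expected difference between the values of $r_n$ with $e_t$ open and with $e_t$ closed.

The variables $1\{e_t\text{ open}\}-p$ are orthogonal and have variance $p(1-p)$. Their covariances with $r_n$ are $p(1-p)\psi_t$. By Bessel's inequality,
$$\mathrm{Var}(r_n)\ge p(1-p)\sum_{t=1}^n\psi_t^2.\tag{13}$$

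Fix $t\in[n/3,2n/3]$ and put $s=n-t$. Let $B_*=\{-2,-4,\dots\}$, viewed as a subset of $\ell_0$. For $y\equiv s\pmod2$, let $J_y=[y,\infty)\times\{s\}$. For deterministic $B\subset B_*$ define
$$\Phi(B)=\sum_yP(0\to J_y,\ B\not\to J_y).$$
By the Markov property, $\psi_t=2E\Phi(B_t)$, where $B_t=(\zeta_t-r_{t-1}-1)\cap B_*$.

Translating all the $J_y$ to one fixed half-line turns $\Phi(B_*)$ into a sum over the position of the leftmost vertex of $\ell_0$ joined to that half-line. Hence $\Phi(B_*)=1$.

Let $\Gamma$ be the rightmost open path from $0$ to $\ell_s$. For a path $\gamma$ from $0$ to $J_y$, put $h_{\gamma,y}(B)=P(B\not\to\gamma\cup J_y)$. This event depends only on edges to the left of $\gamma$, and $\{\Gamma=\gamma\}$ does not depend on those edges. Thus
$$\Phi(B)=\sum_{\gamma,y}P(\Gamma=\gamma)\,h_{\gamma,y}(B).$$
In particular, $\mu(\gamma,y)=P(\Gamma=\gamma)\,h_{\gamma,y}(B_*)$ is a probability measure.

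**Step 2: each gap gains a constant factor.** Let $K$ be a large constant, chosen in Step 3, and write $W=W_m=Kw(m)$. By Lemma 4, for large $n$ there is a set $\mathcal M$ of at least $c\log n$ scales $m\le n/4$, all large in terms of $K$, whose consecutive members satisfy $m'\ge8m$ and $w(m')\ge10w(m)$.

Call $m\in\mathcal M$ *useful* for $(B,\gamma)$ if
$$B\cap[-9W,-6W]=\emptyset\qquad\text{and}\qquad\gamma\le3W\text{ on }[0,m].$$
Let $Z(B,\gamma)$ be the number of useful scales. We claim that, for some $c=c(K)>0$,
$$h_{\gamma,y}(B_*)\le e^{-cZ(B,\gamma)}\,h_{\gamma,y}(B).\tag{14}$$

Define
$$Q_m=([-8W,-7W]\times[0,m])\cup([-8W,3W]\times[m/2,m]),$$
$$S_m=([-9W,4W]\times[0,m])\setminus((-W,W)\times[0,m/4)).$$
The sets $S_m$ are disjoint, and $Q_m\subset S_m$. Let $F_m$ be the event that no open path in $S_m$ has extent $W$ or duration $m/4$. These events are independent and decreasing, and each has probability at least $c$.

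Let $\mathcal K$ be the set of vertices reached from $B$. If $m$ is useful and $F_m$ occurs, then $\mathcal K\cap Q_m=\emptyset$. Indeed, following a path from $B$ to $Q_m$ backwards from its end would produce a segment forbidden by $F_m$.

Condition on $\mathcal K$. This determines the event $D=\{B\not\to\gamma\cup J_y\}$ and involves only edges starting in $\mathcal K$. Consider the useful scales with $\mathcal K\cap Q_m=\emptyset$. Independently for each of them, with probability at least $c$, the first rectangle of $Q_m$ is crossed vertically and the second from left to right. This produces an open path from $B_*$ to the line $x=3W$ by time $m$, and that path must meet $\gamma$. Therefore
$$h_{\gamma,y}(B_*)\le E\Big[1_D\prod_{m\text{ useful}}(1-c1_{F_m})\Big]\le P(D)\,(1-c^2)^{Z(B,\gamma)}.$$
The last step is Harris' inequality, since $D$ is decreasing and the product is increasing. This proves (14).

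By (14) and Jensen's inequality,
$$\psi_t\ge2\exp\Big(c\sum_{m\in\mathcal M}P\big(B_t\cap[-9W,-6W]=\emptyset\big)\,\mu\big(\gamma\le3W\text{ on }[0,m]\big)\Big).\tag{15}$$

**Step 3: many scales are useful.** For $k\ge m$, put $u=r_{k-m}$. Let $\mathcal T(k,m)$ be the event that $r_k\ge u-W$ and that neither $[u-2W,u-W]$ nor $[u,u+W]$ is crossed from left to right during $[k-m,k]$.

On this event $|r_k-u|\le W$, and every open path ending at $(r_k,k)$ stays to the right of $u-2W\ge r_k-3W$ during $[k-m,k]$. Given the past up to time $k-m$, the event depends only on edges to the right of $u-2W$.

By telescoping and Lemma 4,
$$\sum_{k=m}^nE(r_k-r_{k-m})\ge-Cm\,w(n)\ge-Cn\,w(m).$$
Also $E(r_k-r_{k-m})^+\le Er_m^+\le Cw(m)$. Hence $\sum_kE(r_k-r_{k-m})^-\le Cn\,w(m)$. Markov's inequality and (3) give
$$\sum_{k=m}^nP(\mathcal T(k,m)^c)\le Cn/K,\tag{16}$$
with $C$ independent of $K$.

Under $\mu$, the path $\gamma$ is an open path from the leftmost vertex joined to a fixed half-line, translated to start at $0$. A rotation by $180^\circ$ turns it into an open path ending at $(r_s,s)$. Thus
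$$\mu(\gamma\le3W\text{ on }[0,m])\ge P(\mathcal T(s,m)).$$

Next take $k=t-1$, and condition on the past up to time $k-m$. With probability at least $c$, independently of $\mathcal T(k,m)$, no open path in $[u-12W,u-3W]\times[k-m,k]$ has extent $W$ or duration $m$. In that case $\zeta_k$ misses $[u-11W,u-4W]$. If $\mathcal T(k,m)$ also holds, then $B_t$ misses $[-9W,-6W]$.

The exponent in (15) is therefore at least
$$c\sum_{m\in\mathcal M}P(\mathcal T(t-1,m))\,P(\mathcal T(n-t,m)).$$
By (16), we can fix $K$ so that each summand has average at least $1/2$ over $t\in[n/3,2n/3]$. By Jensen's inequality, the average of $\psi_t^2$ is then at least $n^{c}$. Now (13) and Lemma 4 give
$$n^{1+c}\lesssim\mathrm{Var}(r_n)\lesssim w(n)^2.\qquad∎$$

## 7. Proof of Theorem 3

By Corollary 10 and Lemma 11, $d\Delta(d)\asymp N$ and $d\lesssim N^{1/(1+a)}$. For $0<s=o(N)$ we have $|\rho(N\pm s)-p_c|\asymp s/N$. Proposition 13 gives
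$$\Delta\big(L(\rho(N\pm s))\big)\asymp N/s.\tag{17}$$
In particular $L(\rho(N\pm Kd))\asymp d$ for each fixed $K$, with constants depending on $K$.

**Connecting to the origin.** Fix $\kappa_1\in(\kappa_0,\kappa)$. By [CJD, Theorem 2], there is $\delta_1>0$ such that the following event $\mathcal O$ has probability tending to one: at height $(1-\delta_1)N$, the cluster has points on both sides of $[-\kappa_1N,\kappa_1N]$. On $\mathcal O$, an open path from $\ell_0$ that stays in this band belongs to the cluster from that height onwards, by path crossing.

Let $d\le s=o(N)$. Put $s_j=2^js$, stopping at the first $j$ with $4s_j\ge N$, and let $I_j=[x-w(s_j),x+w(s_j)]$. Let $E(x,s)$ be the increasing event that, for each $j$:

- $I_j\times[(N-4s_j)^+,N-s_j]$ is crossed vertically;
- $I_j\times[N-2s_j,N-s_j]$ is a switch.

Lemma 6(c) at parameter $\rho(N-d)$ gives
$$P(E(x,s)^c)\le C\exp(-c(s/d)^a).\tag{18}$$
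On $E(x,s)\cap\mathcal O$, the cluster crosses the switch $I_0\times[N-2s,N-s]$ vertically. It also reaches both lateral sides of this switch, so $Y(x)\ge N-2s$.

**Proof of (a).** Tightness from below follows from (18).

Suppose the cluster meets the column at a height in $[N+kd,N+(k+1)d]$. Then an open path of duration $(k-1)d$, lying above height $N+d$, ends there. By the time reversal of Lemma 6(a) at $\rho(N+d)$, this has probability at most $Ce^{-ck}$. Summing over $k$ gives tightness from above.

Now fix $K$, and choose a constant $K'$ so large that $E(x,K'd)$ and $\{Y(x)\le N+K'd\}$ both have probability at least $1/2$.

By Lemma 5 at $\rho(N+Kd)$, the column is crossed vertically from height $N-2K'd$ to height $N+Kd$ with probability at least $c_K$. Intersecting with $E(x,K'd)$ and $\mathcal O$ gives
$$\liminf P(Y(x)\ge N+Kd)>0.$$

By Lemma 5 at $\rho(N-(K+1)d)$, with probability at least $c_K$ no open path of duration $d$ ends in the column between heights $N-Kd$ and $N+K'd$. Intersecting with the decreasing event $\{Y(x)\le N+K'd\}$ gives
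$$\liminf P(Y(x)<N-Kd)>0.$$

**Proof of (b).** Let $m=d(N/\log N)$ and $h=m\log N$. Then $h=o(N)$ and $\Delta(m)\asymp N/h$. By (17), $L(\rho(N+h))\asymp m$.

The cluster has $O(N)$ vertices at height $N+h$. Lemma 6(a) gives
$$P(Y>N+(K+1)h)\le CNe^{-cK\log N},$$
which tends to zero when $K$ is large.

For the lower bound, let $s=bh$, where $b>0$ is a small constant. Lemma 11 gives $(d/m)^{1+a}\lesssim\log N$, so $s/d\to\infty$.

Choose $\gtrsim N^a$ disjoint columns $[x-w(m),x+w(m)]$ with $|x|\le\kappa_0N$. Let $V_x$ be the event that the column at $x$ is crossed vertically from height $N-2s$ to height $N+s$. These events are independent, and (5) gives $P(V_x)\ge cN^{-Cb}$. For small $b$, the expected number $\mathsf m$ of crossed columns tends to infinity. So at least $\mathsf m/2$ columns are crossed with probability tending to one.

By Harris' inequality and (18),
$$P(V_x\cap E(x,s)^c)\le P(V_x)\,P(E(x,s)^c)=o(P(V_x))$$
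uniformly in $x$. By Markov's inequality, with probability tending to one, $V_x\cap E(x,s)$ occurs for some $x$. On $\mathcal O$, switching then gives $Y\ge N+bh$. ∎
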